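\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\On}{\mathcal{O}_n}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\hg}{\widehat{\gamma}}
\newcommand{\cp}{C^*(E){\rtimes_\gamma}\R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cspa}{\overline{span}}
\DeclareMathOperator{\Ad}{Ad}

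\begin{document}
\title{Uniqueness of Arveson's spectral $C^*$-algebras\\ and of their gauge actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\footnotesize
We study Arveson's spectral $C^*$-algebras, the continuous analogues of the Cuntz algebra $\Oi$.
We prove that the spectral algebra of every non-trivial product system, with or without units, is isomorphic to $\Ot\otimes\K$, and that its crossed product by the gauge action is purely infinite and AF-embeddable.
We then show that any two of these algebras are isomorphic by a map which intertwines the gauge actions.}
\end{abstract}

\section{Introduction}

W. Arveson showed that $E_0$-semigroups on a type I factor are classified, up to cocycle conjugacy, by their product systems \cite{A1}.
To a product system $E$ he attached a nuclear $C^*$-algebra $C^*(E)$, the spectral algebra, whose representations correspond to those of $E$ \cite{A2}.
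It is generated by $E$ much as $\Oi$ is generated by the tensor powers of a Hilbert space, and it carries a gauge action $\gamma$ of $\R$.
The problem of identifying these algebras, and of deciding how much of $E$ they remember, goes back to this work.
Arveson proved that $C^*(E)$ is simple when $E$ is non-trivial and has a unit, that is, a non-zero measurable multiplicative section.
J. Zacharias analysed $C^*(E)$ by means of its crossed product by $\gamma$ and found projections in it \cite{Z1}, and he proved pure infiniteness for systems with a unit \cite{Z2}.
I. Hirshberg, extending results of Zacharias, showed that the $K$-theory of $C^*(E)$ always vanishes \cite{H}.
For accounts of the subject, see \cite[Chapter 4]{A3} and \cite{HZ}.
With the Kirchberg--Phillips theorem, this line of work leads to $\Ot\otimes\K$ when $E$ has a unit.
However, R. T. Powers found a product system without units \cite{Po}, and B. Tsirelson found a continuum of them \cite{T}.
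For these systems, which are said to be of type III, the problem has to our knowledge remained open.
We also know of no earlier result which decides whether the gauge action distinguishes product systems, even among those of type I.

Here we settle both questions.
For every non-trivial product system $E$ we have $C^*(E)\cong\Ot\otimes\K$ (Theorem \ref{O2}), and the pair $(C^*(E),\gamma)$ is independent of $E$ up to conjugacy (Theorem \ref{main}).
Neither a stabilization nor a cocycle perturbation is needed in the second statement.

Our method is a continuous version of the one used by T. Katsura \cite{Ka} for crossed products of $\On$ by quasi-free actions.
There the isometries translate a commutative subalgebra.
When all of them translate in one direction, long words move a compact set off itself, and this gives the crossed product an inductive structure and an AF-embedding.
To prove pure infiniteness, Katsura compresses a positive element by an isometry built from the word $S_1^kS_2$ and then compares it with a projection coming from a scaling element; these two devices originate in \cite{C}, \cite{BC} and \cite{KK}.
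In a product system, a unit is the natural substitute for the powers $S_1^k$.
We observe that every product system has a section which is almost a unit at small scales.
The word $S_1^kS_2$ then becomes a superposition of words in which the position of the letter $S_2$ varies, and Plancherel's theorem keeps the errors under control.
The price is a gauge translation of unknown size, which we remove with the help of a projection.

Section \ref{PRE} contains the definitions, the almost multiplicative section, and the results which we quote.
In Section \ref{PI} we prove pure infiniteness in a form which respects the gauge action.
In Section \ref{AFE} we use positivity of the lengths to find all ideals of $\cp$.
From this we identify $C^*(E)$, and show that the crossed product is AF-embeddable and that the dual action has the Rokhlin property.
In the last section we recover $(C^*(E),\gamma)$ from the dual action and one ideal, and finish with G. Szab\'o's classification of Rokhlin flows \cite{S}.

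\section{Preliminaries}\label{PRE}

Inner products of Hilbert spaces are linear in the first variable, and ideals are closed and two-sided.
A {\em product system} is a standard Borel family $E=\{E_t\}_{t>0}$ of non-zero separable Hilbert spaces, isomorphic to a constant family, with an associative Borel multiplication which induces unitaries $E_s\otimes E_t\to E_{s+t}$.
The common dimension of the $E_t$ is $1$ or $\infty$.
We always assume that $E$ is {\em non-trivial}, which means that it is $\infty$.

Let $\F=L^2(E)$ be the space of square integrable sections, with norm $\|\cdot\|$, and let $\F_c\subset\F\cap L^1(E)$ consist of the elements of $\F$ with bounded support.
Put $(N\xi)(t)=t\xi(t)$ and $U_s=e^{isN}$.
For $v\in E_r$, define operators on $\F$ by
$$(S_v\xi)(t)=v\,\xi(t-r),\qquad (R_v\xi)(t)=\xi(t-r)\,v\qquad(t>r),$$
both being $0$ for $t\leq r$.
Then $\|S_v\xi\|=\|R_v\xi\|=\|v\|\|\xi\|$.
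For $f\in L^1(E)$, put $S_f=\int_0^\infty S_{f(r)}dr$.
We have $\|S_f\|\leq\|f\|_1$ and $S_fS_g=S_{f*g}$, where $*$ is convolution.
For $v\in E_s$ and $w\in E_{s+r}$, we write $v^*w$ for the vector of $E_r$ with $S_v^*S_w=S_{v^*w}$.
Then
\begin{equation}\label{wick}
S_f^*S_g=S_{h_{f,g}}+S_{h_{g,f}}^*,\qquad h_{f,g}(r)=\int_0^\infty f(s)^*g(s+r)\,ds.
\end{equation}
For $f\in\F\cap L^1(E)$ and $g\in\F$, the same integral satisfies
\begin{equation}\label{h}
h_{f,g}=S_f^*g,\qquad \ip{h_{f,g}(r)}{v}=\ip{g}{R_vf}\quad(v\in E_r),\qquad\|h_{f,g}(r)\|\leq\|f\|\|g\|.
\end{equation}

\begin{definition}
The {\em spectral algebra} of $E$ is $C^*(E)=\cspa\{S_fS_g^*\mid f,g\in L^1(E)\}$.
The {\em gauge action} is $\gamma_t=\Ad U_t$, so that $\gamma_t(S_v)=e^{itr}S_v$ for $v\in E_r$.
\end{definition}

Arveson defines $C^*(E)$ by a universal property, and proves that it is nuclear and that its representation on $\F$ is faithful (\cite{A2}, \cite[Chapter 4]{A3}).
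So the definition above agrees with his.
We write $A=C^*(E)$, and $\partial$ for the generator of $\gamma$.

Each $S_f$ belongs to $A$.
Indeed, let $(d_n)$ be an approximate unit of $A$.
For every $k\in L^1(E)$ we have $(1-d_n)S_k\to0$, because $S_kS_k^*\in A$.
By (\ref{wick}), $\|S_f(1-d_n)\|^2\leq2\|(1-d_n)S_{h_{f,f}}\|\to0$, and $S_fd_n\in A$.
Since $S_vS_f$ and $S_v^*S_f$ have the form $S_k+S_{k'}^*$, each $S_v$ is a multiplier of $A$.

For $r>0$, define a normal injective endomorphism of $B(\F)$ by $\beta_r(T)=\sum_iR_{v_i}TR_{v_i}^*$, where $(v_i)$ is an orthonormal basis of $E_r$.
We have $\beta_r\beta_s=\beta_{r+s}$ and $\beta_r(T)R_v=R_vT$ for $v\in E_r$.
We denote the operator $\xi\mapsto\ip{\xi}{g}f$ by $\theta_{f,g}$.
The next lemma is a consequence of the automatic continuity of such semigroups (compare \cite{A1}), and may be known to experts.

\begin{lemma}\label{unit}
There is a Borel section $u$ of unit vectors $u_r\in E_r$ with the following properties.
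\begin{enumerate}
\item[(i)] $\kappa(\delta)=\sup\{\|u_ru_s-u_{r+s}\|\mid r+s\leq\delta\}$ tends to $0$ as $\delta\to0$.
\item[(ii)] As $r\to0$, $S_{u_r}\to1$ strongly on $\F$ and strictly in $M(A)$.
\item[(iii)] For $f,g\in\F_c$, $\|h_{f,g}(r)-\ip{g}{f}u_r\|\to0$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preduals of the $\beta_r$ form a weakly measurable contraction semigroup on a separable Banach space, which is therefore strongly continuous for $r>0$ \cite[Chapter X]{HP}.
The predual of $\beta_1$ has dense range, so the semigroup also tends strongly to the identity as $r\to0$.
Hence $\beta_r(T)\to T$ weakly for all $T$.
Applying this to $T^*T$ as well, we see that the convergence is strong.

Fix a unit vector $\xi\in\F_c$.
By (\ref{h}), $R_{h_{\xi,\xi}(r)}\xi=\beta_r(\theta_{\xi,\xi})\xi\to\xi$.
Let $u$ be a Borel section of unit vectors which is the normalization of $h_{\xi,\xi}$ near $0$.
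Then $R_{u_r}T\xi=\beta_r(T)R_{u_r}\xi\to T\xi$ for every $T$, so $R_{u_r}\to1$ strongly.
Now (i) follows from $\|u_ru_s-u_{r+s}\|=\|R_{u_s}R_{u_r}\xi-R_{u_{r+s}}\xi\|$, and (iii) follows from
$$\ip{h_{f,g}(r)-\ip{g}{f}u_r}{v}=\ip{g-R_{u_r}g}{R_vf}\qquad(v\in E_r).$$

The same argument with left multiplication gives unit vectors $u_r'\in E_r$ with $S_{u_r'}\to1$ strongly.
Let $k=\delta^{-1/2}1_{(0,\delta)}u\in\F$.
For $r<\delta$,
$$\|u_r-u_r'\|=\|S_{u_r}k-S_{u_r'}k\|\leq\kappa(\delta)+\sqrt{2r/\delta}+\|k-S_{u'_r}k\|.$$
Hence $\|u_r-u_r'\|\to0$, and $S_{u_r}\to1$ strongly.
It follows that $\|S_{u_r}f-f\|_1\to0$ for $f\in\F_c$, and so $S_{u_r}a\to a$ for $a\in A$.
Finally, $\|S_{u_r}^*a-a\|\leq\|a-S_{u_r}a\|$.
\end{proof}

For a flow $\alpha$ on a separable $C^*$-algebra $C$, let $C_{\infty,\alpha}\subset\ell^\infty(C)/c_0(C)$ consist of the classes of sequences $(x_n)$ for which $t\mapsto(\alpha_t(x_n))_n$ is norm continuous.
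Let $F_\alpha(C)$ be the quotient of $C_{\infty,\alpha}\cap C'$ by the annihilator of $C$.
The flow has the {\em Rokhlin property} if for each $p>0$ there is a unitary $w\in F_\alpha(C)$ with $\alpha_t(w)=e^{ipt}w$ for all $t$.
We will use the following known results, in which all algebras are separable.

\begin{enumerate}
\item[(F1)] A nuclear, stable, simple, purely infinite, $KK$-contractible algebra is isomorphic to $\Ot\otimes\K$ (the Kirchberg--Phillips theorem \cite{Ph}).
\item[(F2)] An $\Oi$-absorbing algebra is purely infinite.
Pure infiniteness passes to ideals and to Morita equivalent algebras.
A purely infinite algebra with no non-zero unital quotient is stable \cite{KR1}.
\item[(F3)] Let $C$ be nuclear.
Let $\mathcal C$ be a convex cone of completely positive maps $C\to C$ which contains, with $\Phi$, all maps $z\mapsto\sum_{i,j=1}^nb_i^*\Phi(c_i^*zc_j)b_j$ and $z\mapsto b^*\Phi(z)b$, where $b,b_i,c_i\in C$.
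If each $z\in C$ lies in the ideal generated by $\{\Phi(z)\mid\Phi\in\mathcal C\}$, then the identity map is in the point-norm closure of $\mathcal C$ \cite[Section 4]{KR2}.
\item[(F4)] If $\Oi$ embeds unitally into $F_\alpha(C)$, then $C\cong C\otimes\Oi$ \cite{Ki}.
\item[(F5)] For a suitable real sequence $(\omega_j)$, the quasi-free flow $s_j\mapsto e^{it\omega_j}s_j$ on $\Oi$ has the Rokhlin property \cite{BKR}.
\item[(F6)] Let $C$ be nuclear and $\Oi$-absorbing.
If all its ideals are $KK$-contractible, then $C\cong C\otimes\Ot$ \cite{G3}.
If its primitive ideal space has no non-empty compact open subset, then $C$ is AF-embeddable \cite{G2}.
\item[(F7)] Every order isomorphism between the ideal lattices of two nuclear, stable, $\Ot$-absorbing algebras is induced by an isomorphism (Kirchberg; see \cite{G1}).
\item[(F8)] Two Rokhlin flows on a nuclear $\Oi$-absorbing algebra which act in the same way on its ideals are cocycle conjugate via an approximately inner automorphism \cite[Theorem B]{S}.
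\item[(F9)] If $\cX$ is a full Hilbert $C$-module, and both $C$ and the algebra of compact operators on $\cX$ are stable, then $\cX\cong C$ as Hilbert $C$-modules \cite[Section 3]{BGR}.
\end{enumerate}

\section{Pure infiniteness of $C^*(E)$}\label{PI}

Zacharias' theorem \cite{Z2} concerns systems with a unit.
In this section we work with the section $u$ of Lemma \ref{unit} instead.
We show that the vector states of $\F$ can be realized by compressions inside $A$, compatibly with $\gamma$ (Proposition \ref{V}).
The first lemma corresponds to the compression lemma of \cite[Section 4]{Ka}.
The vector $w$ in it is not a unit vector, and we have no control over $p$.

\begin{lemma}\label{word}
Let $\cS\subset\F_c$ be finite, let $a\in A$ be a contraction, and let $\e>0$.
There exist $l\in(0,\e)$, $w\in E_l$ and $p\in\R$ such that, for all $f,g\in\cS$,
\begin{enumerate}
\item[(i)] $\|S_fS_w\|\leq3\|f\|+\e$,
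\item[(ii)] $\|S_{h_{f,g}}^*S_w\|\leq\e$,
\item[(iii)] $\big\|\gamma_p(a)^*\big(S_w^*S_f^*S_gS_w-\ip{g}{f}1\big)\gamma_p(a)\big\|\leq\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $M\geq1$ with $\|f\|^2\leq M$ for $f\in\cS$, and let $0<\eta<1$.
By Lemma \ref{unit}, there is $\delta\in(0,\eta^2)$ such that $8\kappa(4\delta)<\eta$ and
$$\|h_{f,g}(r)-\ip{g}{f}u_r\|\leq\eta,\qquad\|S_{u_r}a-a\|\leq\eta\qquad(0<r\leq2\delta,\ f,g\in\cS).$$
For a unit vector $v\in E_\delta$, to be chosen below, define vectors of $E_{5\delta}$ by
$$m(s)=u_s\,v\,u_{4\delta-s}\quad(0<s<4\delta),\qquad
w_r(p)=\int_r^{r+\delta}e^{-ips}m(s)\,ds\quad(0\leq r\leq2\delta).$$
We consider three functions of $p\in\R$:
\begin{align*}
c(p)&=2\,\mathrm{Re}\int_0^{2\delta}\ip{w_r(p)}{w_0(p)}\,dr,\\
D_1(p)&=\int_0^{2\delta}\|u_rw_0(p)-e^{ipr}w_r(p)u_r\|\,dr,\\
D_2(p)&=\sum_{f,g\in\cS}\int_{2\delta}^\infty\|S_{h_{f,g}(r)}^*S_{w_0(p)}\|\,dr.
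\end{align*}
We integrate them against the measure $dp/2\pi$.
Since $\|m(s)\|=1$, Plancherel's theorem gives
$$\int\|w_0\|^2=\delta,\qquad\int c=2\int_0^\delta(\delta-r)\,dr=\delta^2.$$
The vector in $D_1$ is the Fourier transform of $s\mapsto u_rm(s)-m(s+r)u_r$ on $(0,\delta)$, and this function has norm at most $2\kappa(4\delta)$.
By Plancherel's theorem and Minkowski's inequality,
$$\int D_1^2\leq16\kappa(4\delta)^2\delta^3<\eta^2\delta^3/4.$$

Next let $h=h_{f,g}$ and $r>2\delta$.
As $w$ runs through $E_{5\delta}$, the operators $S_{h(r)}^*S_w$ are all scalars, or all of the form $S_{v'}$, or all of the form $S_{v'}^*$, with $v'$ in a fixed fibre.
So the operator norm on them is a Hilbert space norm, and Plancherel's theorem applies again:
$$\int\|S_{h(r)}^*S_{w_0}\|^2=\int_0^\delta\|S_{h(r)}^*S_{m(s)}\|^2ds\leq\int_0^\delta\|v^*(u_s^*h(r))\|^2ds.$$
Here $u_s^*h(r)\in E_{r-s}$ and $r-s>\delta$.
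Thus the last integrand tends to $0$ when $v$ runs through an orthonormal basis of the infinite dimensional space $E_\delta$.
Since $h$ is integrable, Minkowski's inequality and dominated convergence allow us to choose $v$ with $\int D_2^2<\eta^2\delta^3/4$.

Comparing the integrals, we find $p\in\R$ with
$$c(p)>\frac{\delta}{2}\|w_0(p)\|^2+\frac{D_1(p)^2+D_2(p)^2}{\eta^2\delta}.$$
Fix this $p$.
From now on we write $w_r$, $D_1$, $D_2$ for $w_r(p)$, $D_1(p)$, $D_2(p)$ divided by $c(p)^{1/2}$.
Put $w=w_0$, $l=5\delta$ and $\mu=\int_0^{2\delta}\ip{w_r}{w}dr$.
Then
$$\mu+\overline\mu=1,\qquad\delta\|w\|^2\leq2,\qquad D_j\leq\eta\sqrt\delta,\qquad\|w\|D_j\leq2\eta\quad(j=1,2).$$
Splitting the integrals over $r$ at $2\delta$, and using (\ref{wick}) and (\ref{h}), we get
\begin{align*}
\|S_fS_w\|^2&\leq2\big(2\delta\|f\|^2\|w\|^2+\|w\|D_2\big)\leq8\|f\|^2+4\eta,\\
\|S_{h_{f,g}}^*S_w\|&\leq2\delta M\|w\|+D_2\leq4M\eta.
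\end{align*}

For (iii), we modify $\int_0^\infty S_w^*S_{h_{f,g}(r)}S_w\gamma_p(a)\,dr$ in four steps.
Dropping the part $r>2\delta$ changes it by at most $2\eta$.
Replacing $h_{f,g}(r)$ by $\ip{g}{f}u_r$ changes it by at most $2\delta\|w\|^2\eta\leq4\eta$.
Replacing $u_rw$ by $e^{ipr}w_ru_r$ changes it by at most $M\|w\|D_1\leq2M\eta$.
We have now reached
$$\ip{g}{f}\int_0^{2\delta}\ip{w_r}{w}\,\gamma_p(S_{u_r}a)\,dr.$$
Since $\int_0^{2\delta}\|w_r\|dr\leq2\delta\|w\|+D_1$, replacing $S_{u_r}a$ by $a$ changes this by at most $6M\eta$.
Altogether,
$$\big\|\gamma_p(a)^*\big(S_w^*S_{h_{f,g}}S_w-\mu\ip{g}{f}1\big)\gamma_p(a)\big\|\leq14M\eta.$$
Add the adjoint of the same expression with $f$ and $g$ exchanged.
By (\ref{wick}) and $\mu+\overline\mu=1$, the norm in (iii) is at most $28M\eta$.
A sufficiently small $\eta$ gives all the assertions.
\end{proof}

Condition (ii) will be used through the following identity, which comes from (\ref{wick}) and (\ref{h}).
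For $x=S_kS_f^*$ with $k,f\in\F_c$, and for $g\in\F_c$, we have $xg\in\F_c$ and
\begin{equation}\label{module}
xS_gS_w-S_{xg}S_w=S_kS_{h_{g,f}}^*S_w.
\end{equation}

To remove $p$ we need projections, since a projection is equivalent to its gauge translates.
We obtain them by imitating the Cayley transform of a semigroup of isometries.

\begin{lemma}\label{proj}
For $\e>0$, there exist a projection $q\in A$ in the domain of $\partial$ and a unit vector $f\in\F_c$ such that $\|\partial q\|$, $\|qf-f\|$ and $\|Nf\|$ are less than $\e$.
\end{lemma}

\begin{proof}
For $\delta>0$, put $k(r)=2\delta^{-1}e^{-r/\delta}u_r$, $h=h_{k,k}$ and $T=1-S_k$.
Then
$$\|h(r)-k(r)\|\leq\|k(r)\|\int_0^\infty2\delta^{-1}e^{-2s/\delta}\kappa(r+s)\,ds.$$
We have $\kappa\leq2$.
Rescaling $r$ and $s$ by $\delta$ and using dominated convergence, we see that $\|h-k\|_1$ and $\|h-k\|/\|k\|$ tend to $0$ with $\delta$.
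By (\ref{wick}) and (\ref{h}),
$$T^*T=1+S_{h-k}+S_{h-k}^*,\qquad T^*k=k-h.$$
Hence for small $\delta$ we get a projection $q=1-T(T^*T)^{-1}T^*\in A$, and $\|qk-k\|/\|k\|\to0$.
Since $\|\partial T\|\leq\|Nk\|_1=2\delta$, the projection $q$ is in the domain of $\partial$ and $\|\partial q\|\to0$.
For small $\delta$, we can take for $f$ the normalization of $1_{(0,\sqrt\delta)}k$.
\end{proof}

The next lemma is a standard perturbation argument.
What matters is that the bound does not depend on $p$.

\begin{lemma}\label{transport}
Let $q\in A$ be a projection in the domain of $\partial$, and let $p\in\R$.
There is a unitary $z$ in the unitization of $A$ such that $zqz^*=\gamma_p(q)$ and $\|\gamma_t(z)-z\|\leq4|t|\|\partial q\|$ for all $t$.
\end{lemma}

\begin{proof}
The self-adjoint element $b=i[\partial q,q]$ satisfies $\partial q+i[b,q]=0$, so $e^{it(N+b)}$ commutes with $q$.
By the Dyson expansion, $z_t=e^{itN}e^{-it(N+b)}$ lies in the unitization of $A$, and $\|z_t-1\|\leq|t|\|b\|$.
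We have $z_pqz_p^*=\gamma_p(q)$ and $\gamma_t(z_p)z_t=z_{t+p}=\gamma_p(z_t)z_p$.
So $z=z_p$ works.
\end{proof}

\begin{lemma}\label{big}
There exist projections $q_n\in A$ and a bounded sequence $c_n\in q_nA$ such that $\|\partial q_n\|\to0$, $\|\partial c_n\|\to0$ and $c_n^*c_n\to1$ strictly.
\end{lemma}

\begin{proof}
The contractions $a_n=n\int_0^{1/n}S_{u_r}dr\in A$ tend to $1$ strictly, and $\|\partial a_n\|\leq1/n$.
Take $q_n'$ and $f_n$ from Lemma \ref{proj} for $\e=1/n$.
Take a finite sum $x_n$ of elements $S_kS_f^*$, with $k,f\in\F_c$, such that $\|x_n-q_n'\|<1/n$.
Apply Lemma \ref{word} to $a_n$ and to the set consisting of $f_n$, $Nf_n$, $x_nf_n-f_n$ and the sections which occur in $x_n$.
This gives $l_n$, $w_n$ and $p_n$.
Put $d_n=S_{f_n}S_{w_n}\gamma_{p_n}(a_n)$.

If the tolerances are chosen small enough, then $d_n^*d_n-\gamma_{p_n}(a_n^*a_n)\to0$ by (iii), and $x_nd_n-d_n\to0$ by (\ref{module}), (ii) and (i).
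Moreover, by (i),
$$\partial d_n=iS_{Nf_n}S_{w_n}\gamma_{p_n}(a_n)+il_nd_n+S_{f_n}S_{w_n}\gamma_{p_n}(\partial a_n)\to0.$$
Hence $q_n=\gamma_{-p_n}(q_n')$ and $c_n=\gamma_{-p_n}(q_n'd_n)$ have the required properties.
\end{proof}

We let $A$ and $U_t$ act on the first factor of $\F\otimes\ell^2$.
Embeddings of bimodules into a sequence algebra, as in the next proposition, are used in a related way in \cite{GS}.

\begin{proposition}\label{V}
There is a bounded linear map $V:\F\otimes\ell^2\to A_{\infty,\gamma}$ such that
$$aV_\xi=V_{a\xi},\qquad\gamma_t(V_\xi)=V_{U_t\xi},\qquad V_\xi^*V_\eta\,a=\ip{\eta}{\xi}a$$
for all $\xi,\eta\in\F\otimes\ell^2$, $a\in A$ and $t\in\R$.
\end{proposition}

\begin{proof}
For each $n$, let $(v_{n,j})_j$ be an orthonormal sequence in $E_{1/n}$.
Take $q_n,c_n$ from Lemma \ref{big}.
Since $A$ is separable, after passing to a subsequence of $(q_n,c_n)$ we have
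\begin{equation}\label{ortho}
S_{v_{n,i}}^*c_n^*c_nS_{v_{n,j}}a\to\delta_{i,j}a\qquad(a\in A).
\end{equation}
Choose a countable $\Q[i]$-subspace $\F_0\subset\F_c$ which is dense in $\F$ and in $L^1(E)$, and which is invariant under $N$, under $U_t$ for $t\in\Q$, and under $S_kS_f^*$ for $k,f\in\F_0$.
Apply Lemma \ref{word} with $a=q_n$, $\e=1/n$ and finite sets increasing to $\F_0$, to get $l_n,w_n,p_n$.
Let $z_n$ be the unitary given by Lemma \ref{transport} for $q_n$ and $p_n$.
With $(\delta_j)$ the standard basis of $\ell^2$, define
$$V_{f\otimes\delta_j}=\big(S_fS_{w_n}z_nc_nS_{v_{n,j}}\big)_n\in\ell^\infty(A)/c_0(A)\qquad(f\in\F_0).$$

Write $c=(c_n)_n$ and $s_j=(S_{v_{n,j}})_n$.
Since $z_nc_n=\gamma_{p_n}(q_n)z_nc_n$, Lemma \ref{word} (iii) gives
\begin{equation}\label{gram}
V_{f\otimes\delta_i}^*V_{g\otimes\delta_j}=\ip{g}{f}\,s_i^*c^*cs_j.
\end{equation}
We extend $V$ additively to finite sums $\xi=\sum_jf_j\otimes\delta_j$.
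The Gram matrix of the $f_j$ is positive and $s_i^*s_j=\delta_{i,j}$, so $\|V_\xi\|\leq\|c\|\|\xi\|$.
Thus $V$ extends to a bounded linear map on $\F\otimes\ell^2$.
The third identity follows from (\ref{ortho}) and (\ref{gram}).
The first follows from (\ref{module}), Lemma \ref{word} (ii) and density.

For $b_n=z_nc_nS_{v_{n,j}}$, we have $\gamma_t(b_n)-b_n\to0$ uniformly for $t$ in compact sets.
For $f\in\F_0$, both $S_fS_{w_n}$ and $\partial(S_fS_{w_n})=iS_{Nf}S_{w_n}+il_nS_fS_{w_n}$ are bounded in $n$ by Lemma \ref{word} (i).
Hence $V$ takes values in $A_{\infty,\gamma}$.
Since $\gamma_t(S_fS_{w_n})=e^{itl_n}S_{U_tf}S_{w_n}$, the second identity holds for rational $t$, and then for all $t$ by continuity.
\end{proof}

\begin{theorem}\label{pi}
For every non-trivial product system $E$, the algebra $C^*(E)$ is simple, purely infinite and stable.
\end{theorem}

\begin{proof}
The algebra $A$ acts non-degenerately on $\F$ by Lemma \ref{unit} (ii).
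Since $\|S_g^*1_{(0,\delta)}(N)\|\leq\int_0^\delta\|g(r)\|dr$, we have $\|x1_{(0,\delta)}(N)\|\to0$ as $\delta\to0$ for each $x\in A$.
So $A$ has no unit.

Let $x,a\in A$ be positive with $x\neq0$.
Take $\xi\in\F\otimes\ell^2$ with $\ip{x\xi}{\xi}=1$.
Then $(V_\xi a^{1/2})^*x(V_\xi a^{1/2})=a$, so there are $b_n\in A$ with $b_n^*xb_n\to a$.
Hence $A$ is simple and purely infinite.
It is stable by (F2).
\end{proof}

\section{AF-embeddability of $\cp$}\label{AFE}

Katsura proved that the crossed product of $\On$ by a quasi-free flow with positive frequencies is AF-embeddable \cite[Section 3]{Ka}.
The frequencies of $\gamma$ are the lengths $r>0$, and we will reach the same conclusion for $B=\cp$ (Theorem \ref{embed}).
On the way we determine the ideals of $B$ and identify $C^*(E)$.

Let $\lambda_t\in M(B)$ be the canonical unitaries.
We regard $C_0(\R)$ as a subalgebra of $M(B)$, in such a way that $\lambda_t$ is the function $y\mapsto e^{ity}$.
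With $(\sigma_r\varphi)(y)=\varphi(y+r)$, we have
\begin{equation}\label{shift}
\varphi S_v=S_v\,\sigma_r\varphi\qquad(v\in E_r,\ \varphi\in C_0(\R)).
\end{equation}
The dual action $\hg$ fixes $A$ and satisfies $\hg_s(\varphi)=\sigma_s\varphi$.
For $y\in\R$, let $\pi_y$ be the representation of $B$ on $\F$ which is the identity on $A$ and sends $\varphi$ to $\varphi(N+y)$.
Then $\pi_y\hg_s=\pi_{y+s}$, so $y\mapsto\pi_y(z)$ is norm continuous for $z\in B$.
The ideal $\bigcap_y\ker\pi_y$ is proper and $\hg$-invariant, hence it is $0$ by Takai duality and the simplicity of $A$.

The elements $S_f\varphi S_g^*$ with $f,g\in\F_c$ and $\varphi\in C_c(\R)$ span a dense subspace of $B$.
This follows from $S_f\lambda_tS_g^*=S_fS_{U_tg}^*\lambda_t$ and a partition of unity in $t$.
For $y\in\R$, define
\begin{align*}
I_y&=\cspa\{S_f\varphi S_g^*\mid f,g\in\F_c,\ \varphi\in C_c((-\infty,y))\},\\
B_y&=\cspa\{S_f\varphi S_g^*\mid f,g\in\F_c,\ \varphi\in C_c((y,\infty))\},
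\end{align*}
and put $I_{-\infty}=0$, $I_\infty=B$.
Note that $\hg_s(I_y)=I_{y-s}$, and that for $y>-\infty$ the space $I_y$ is the closure of $\bigcup_{y'<y}I_{y'}$.
The estimate in the next proof is the counterpart of Katsura's lemma on long words.

\begin{lemma}\label{split}
For $y\in\R$, $I_y$ is an ideal, $B_y$ is a $C^*$-subalgebra, and $B=I_y+B_y$.
\end{lemma}

\begin{proof}
Cut $h\in\F_c$ into pieces $h_i$ supported in short intervals, and pick $r_i$ in these intervals.
By (\ref{shift}), $\varphi S_h$ is a norm limit of the sums $\sum_iS_{h_i}\sigma_{r_i}\varphi$.
So by (\ref{wick}), the product $(S_f\varphi S_g^*)(S_{f'}\psi S_{g'}^*)$ is a limit of sums of elements $S_k\chi S_{k'}^*$, where $\chi$ is $(\sigma_r\varphi)\psi$ or $\varphi(\sigma_r\psi)$ with $r>0$.
This proves the first two assertions, and it follows that $I_y+B_y$ is closed.

If $\varphi$ is supported in an interval of length $\rho$, then $\overline\varphi S_v\varphi=0$ for all $v\in E_r$ with $r>\rho$.
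By (\ref{wick}) and (\ref{h}),
$$\|S_f\varphi\|^2\leq2\rho\|f\|^2\|\varphi\|_\infty^2.$$
Hence cutting $\varphi$ down to zero in a small neighborhood of $y$ changes $S_f\varphi S_g^*$ as little as we please.
So $I_y+B_y$ is dense.
\end{proof}

For $z\in B$, put $y(z)=\sup\{y\in\R\mid\pi_y(z)\neq0\}\in[-\infty,\infty]$.

\begin{lemma}\label{kernel}
We have $I_y=\{z\in B\mid y(z)\leq y\}$ for $y\in[-\infty,\infty]$, and these ideals are distinct.
For $y\in\R$, we have $I_y\cap B_y=0$.
\end{lemma}

\begin{proof}
The equality is clear for $y=\pm\infty$, so let $y\in\R$.
Since the spectrum of $N$ is $[0,\infty)$, $\pi_{y'}$ vanishes on $I_y$ exactly when $y'\geq y$.
This gives one inclusion and the distinctness.
By (\ref{h}),
$$\pi_y(S_f\varphi S_g^*)=\int_0^\infty\varphi(t+y)\beta_t(\theta_{f,g})\,dt.$$
Therefore $\pi_{y'}(z)=\beta_{y-y'}(\pi_y(z))$ for $z\in B_y$ and $y'<y$.
If $z\in B_y$ and $y(z)\leq y$, then $\pi_y(z)=0$ by continuity, so all $\pi_{y'}(z)$ vanish and $z=0$.
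With Lemma \ref{split}, this proves the remaining assertions.
\end{proof}

Let $\cE$ be the Hilbert $B$-module $\F\otimes\ell^2\otimes B$, with inner product $(\,\cdot\mid\cdot\,)$ linear in the second variable.
Let $\Delta$ be the representation of $B$ on $\cE$ given by the covariant pair $a\otimes1\otimes1$, $U_t\otimes1\otimes\lambda_t$.
We let $\hg$ act on the last factor of $\cE$; then $\hg_s(\Delta(z)\zeta)=\Delta(\hg_s(z))\hg_s(\zeta)$.
For $\zeta\in\cE$, define a completely positive map of $B$ by $\Phi_\zeta(z)=(\zeta\mid\Delta(z)\zeta)$.

\begin{lemma}\label{W}
There is a $\hg$-equivariant linear isometry $W:\cE\to B_{\infty,\hg}$ such that $W(\zeta)^*zW(\zeta')=(\zeta\mid\Delta(z)\zeta')$ for $z\in B$ and $\zeta,\zeta'\in\cE$.
\end{lemma}

\begin{proof}
Put $W(\xi\otimes b)=V_\xi b$ for $\xi\in\F\otimes\ell^2$ and $b\in B$.
Since $AB$ is dense in $B$, Proposition \ref{V} gives $W(\zeta)^*W(\zeta')=(\zeta\mid\zeta')$, so $W$ extends to $\cE$.
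Since $\hg$ fixes $A$, $W$ is equivariant and takes values in $B_{\infty,\hg}$.
Let $z=\int x(t)\lambda_t\,dt$ with $x\in C_c(\R,A)$.
Because $V_\xi\in A_{\infty,\gamma}$, we may integrate in the sequence algebra:
$$zV_\xi b=\int x(t)\gamma_t(V_\xi)\lambda_tb\,dt=\int V_{x(t)U_t\xi}\,\lambda_tb\,dt=W\big(\Delta(z)(\xi\otimes b)\big).$$
The lemma follows by density.
\end{proof}

\begin{proposition}\label{ideals}
\begin{enumerate}
\item[(i)] For $z\in B$, the ideal generated by $z$ and the ideal generated by $\{\Phi_\zeta(z)\mid\zeta\in\cE\}$ are both equal to $I_{y(z)}$.
\item[(ii)] The map $y\mapsto I_y$ is an order isomorphism from $[-\infty,\infty]$ onto the ideal lattice of $B$.
\item[(iii)] Every ideal of $B$ is $KK$-contractible.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Call the two ideals $I$ and $J$.
We have $J\subset I\subset I_{y(z)}$ by Lemmas \ref{W} and \ref{kernel}.
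The functions $\varphi\in C_0(\R)$ with $B\varphi B\subset J$ form an ideal $C_0(O)$ of $C_0(\R)$.
It is invariant under $\sigma_r$ for $r>0$, since $\sigma_r\varphi=S_{u_r}^*\varphi S_{u_r}$.
So $O-r\subset O$.
For $\xi\in\F$ and $b\in B$, we have
$$\Phi_{\xi\otimes\delta_1\otimes b}(z)=b^*\varphi b,\qquad\varphi(y)=\ip{\pi_y(z)\xi}{\xi},$$
with $\varphi\in C_0(\R)$, as one checks for $z=\int x(t)\lambda_tdt$.
By polarization, $\varphi\in C_0(O)$.
Thus $O$ contains every $y$ with $\pi_y(z)\neq0$, and hence contains $(-\infty,y(z))$.
This gives $I_{y(z)}\subset J$.

(ii) By (i), an ideal $I$ equals $I_y$ for $y=\sup_{z\in I}y(z)$.
Now use Lemma \ref{kernel}.

(iii) Let $y\in\R$.
For $s\geq0$, $\hg_s$ maps $I_y$ into itself and so induces an endomorphism of $B/I_y$.
These endomorphisms tend pointwise to $0$ as $s\to\infty$, because $\hg_s$ eventually moves each $S_f\varphi S_g^*$ with $\varphi\in C_c(\R)$ into $I_y$.
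So $B_y\cong B/I_y$ is contractible, and it is nuclear.
The algebra $B$ is the closure of the increasing union of the $B_{-n}$.
It therefore satisfies the universal coefficient theorem and has zero $K$-theory, which means that it is $KK$-contractible \cite{RS}.
The extension of $B/I_y$ by $I_y$ splits, so $I_y$ is $KK$-contractible as well.
\end{proof}

We can now identify the spectral algebra.

\begin{theorem}\label{O2}
For every non-trivial product system $E$, we have $C^*(E)\cong\Ot\otimes\K$.
\end{theorem}

\begin{proof}
The suspension of $A$ is $KK$-equivalent to $B$ \cite{FS}.
So $A$ is $KK$-contractible by Proposition \ref{ideals} (iii), in agreement with \cite{H}.
Apply Theorem \ref{pi} and (F1).
\end{proof}

We turn to the dual action.

\begin{lemma}\label{central}
For a finite set $Z\subset B$ and $\e>0$, there is $\zeta\in\cE$ with $\|\zeta\|\leq1$ such that $\|\Phi_\zeta(z)-z\|\leq\e$ for $z\in Z$ and $\|\hg_s(\zeta)-\zeta\|\leq\e$ for $|s|\leq1/\e$.
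\end{lemma}

\begin{proof}
The maps $\Phi_\zeta$ form a cone as in (F3); it is closed under sums because of the factor $\ell^2$.
By Proposition \ref{ideals} (i), the identity map is in its point-norm closure.
For a positive contraction $d\in B$, the vector $\Delta(d)\zeta$ has norm $\|\Phi_\zeta(d^2)\|^{1/2}$ and defines the map $z\mapsto\Phi_\zeta(dzd)$.
Taking $d$ from an approximate unit and rescaling slightly, we see that vectors of norm at most $1$ suffice.
The approximation can then be made uniform on any compact subset of $B$.

Let $(\tau_sg)(t)=g(t-s)$ on $L^2(\R)$.
Take a unit vector $g\in C_c(\R)$ with $\|\tau_sg-g\|\leq\e$ for $|s|\leq1/\e$.
Take $\zeta_0\in\cE$ of norm at most $1$ such that $\Phi_{\zeta_0}$ is within $\e$ of the identity on $\{\hg_{-t}(z)\mid z\in Z,\ t\in\mathrm{supp}\,g\}$.
Define $\zeta_1\in L^2(\R)\otimes\cE$ by $\zeta_1(t)=g(t)\hg_t(\zeta_0)$.
Then $\|\zeta_1\|\leq1$ and $\|(\tau_s\otimes\hg_s)\zeta_1-\zeta_1\|\leq\|\tau_sg-g\|$.
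For $z\in Z$, the element
$$\big(\zeta_1\mid(1\otimes\Delta(z))\zeta_1\big)=\int|g(t)|^2\,\hg_t\big(\Phi_{\zeta_0}(\hg_{-t}(z))\big)\,dt$$
is within $\e$ of $z$.

The function $y\mapsto\tau_y$ is a unitary multiplier $Y$ of $\K(L^2(\R))\otimes C_0(\R)$.
Let it act on the first and last factors of $L^2(\R)\otimes\F\otimes\ell^2\otimes B$.
It commutes with $1\otimes\Delta(B)$, and $(1\otimes\hg_s)(Y\zeta_1)=Y(\tau_s\otimes\hg_s)\zeta_1$.
After identifying $L^2(\R)\otimes\ell^2$ with $\ell^2$, we may take $\zeta=Y\zeta_1$.
\end{proof}

\begin{proposition}\label{rokhlin}
The algebra $B$ absorbs $\Oi$, and $\hg$ has the Rokhlin property.
\end{proposition}

\begin{proof}
Let $(\omega_j)$ be as in (F5), and let $r_1,r_2,\ldots$ be isometries on $\ell^2$ with orthogonal ranges.
For $\zeta$ as in Lemma \ref{central}, put $\zeta_j=(1\otimes r_j\otimes\lambda_{\omega_j})\zeta$.
The operators $1\otimes r_j\otimes\lambda_{\omega_j}$ commute with $\Delta(B)$, so
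$$(\zeta_i\mid\Delta(z)\zeta_j)=\delta_{i,j}\Phi_\zeta(z),\qquad\|\hg_s(\zeta_j)-e^{is\omega_j}\zeta_j\|=\|\hg_s(\zeta)-\zeta\|.$$
Represent the $W(\zeta_j)$ by sequences of contractions.
These sequences are equicontinuous for $\hg$, so estimates pass to their late terms uniformly for $s$ in compact sets.
Letting $Z$ increase and $\e$ decrease, a diagonal choice gives contractions $t_j\in B_{\infty,\hg}$ with
$$t_i^*zt_j=\delta_{i,j}z\quad(z\in B),\qquad\hg_s(t_j)=e^{is\omega_j}t_j.$$
Then $(zt_j-t_jz)^*(zt_j-t_jz)=z^*(t_j^*t_j-1)z\leq0$, so both sides vanish.
Thus the $t_j$ define isometries with orthogonal ranges in $F_{\hg}(B)$.
We have obtained a unital embedding of $\Oi$ into $F_{\hg}(B)$ which is equivariant for the flow in (F5).

By (F4), $B$ absorbs $\Oi$.
By (F5), for each $p>0$ there are unitaries $w_n\in F_{\hg}(B)$ with $\hg_s(w_n)-e^{ips}w_n\to0$ uniformly on compact sets.
A second diagonal choice gives an exact eigenunitary.
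\end{proof}

\begin{theorem}\label{embed}
For every non-trivial product system $E$, the crossed product $\cp$ is purely infinite, stable, $\Ot$-absorbing and AF-embeddable.
\end{theorem}

\begin{proof}
By Proposition \ref{ideals} (ii), each non-zero ideal of $B$, and each non-zero quotient of an ideal, is the closure of a strictly increasing union of ideals.
So none of these algebras is unital, and the primitive ideal space of $B$ has no non-empty compact open subset.
The theorem now follows from Propositions \ref{ideals} (iii) and \ref{rokhlin}, together with (F2) and (F6).
\end{proof}

\begin{remark}
By (F7), $\cp$ is isomorphic to M. R\o rdam's stable AH-algebra with ideal lattice $[0,1]$ \cite{R}, which absorbs $\Ot$ by \cite{KR2}.
\end{remark}

\section{Conjugacy of the gauge actions on $C^*(E)$}

Szab\'o's theorem (F8) now applies to $\hg$.
Takai duality alone would give conjugacy of the gauge actions only after tensoring with the regular representation.
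To avoid this, we locate $(A,\gamma)$ as a hereditary subalgebra of $D=B\rtimes_{\hg}\R$.
The Hilbert module used for this purpose is modelled on the theory of generalized fixed point algebras (see \cite{M}), but we construct it directly.

Let $\cH=L^2(\R,\F)$.
For $z\in B$ and $\eta\in\cH$, put
$$(z\eta)(y)=\pi_y(z)\eta(y),\qquad(T_s\eta)(y)=\eta(y+s),\qquad(M_t\eta)(y)=e^{-ity}\eta(y).$$
This represents $B$ faithfully, and $T$ implements $\hg$.
The resulting representation of $D\cong A\otimes\K$ is faithful because $A$ is simple.
So we regard $B$ and $D$ as algebras on $\cH$.
The unitary $M_t$ commutes with $B$ and satisfies $M_tT_sM_t^*=e^{its}T_s$.
Hence $\Ad M_t$ is the dual action of $\hg$ on $D$.

For $g\in\F_c$ and $t>0$, define $C_g(t):\F\to E_t$ and $X_g:\cH\to\F$ by
$$C_g(t)\xi=\int_0^tg(r)\xi(t-r)\,dr,\qquad(X_g\eta)(t)=C_g(t)\eta(-t).$$
Both have norm at most $\|g\|$, and $X_gM_t=U_tX_g$ for all $t\in\R$.
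Put
$$\cX=\cspa\{X_gz\mid g\in\F_c,\ z\in B\}.$$

\begin{lemma}\label{X1}
We have $\cspa\,\cX^*\cX=I_0$, and $X_g\in\cX$ for $g\in\F_c$.
\end{lemma}

\begin{proof}
Put $K_{f,g}(t)=C_f(t)^*C_g(t)$ for $t>0$, and $K_{f,g}(t)=0$ for $t\leq0$.
Then $X_f^*X_g$ is multiplication by the function $y\mapsto K_{f,g}(-y)$.
For $f'=S_{u_r}f$ and $g'=S_{u_r}g$, we have $K_{f',g'}(t+r)=K_{f,g}(t)$ for all $t\in\R$.
Therefore
$$\|K_{f,g}(t+r)-K_{f,g}(t)\|\leq\|f-S_{u_r}f\|\|g\|+\|f\|\|g-S_{u_r}g\|,$$
and $K_{f,g}$ is uniformly norm continuous by Lemma \ref{unit} (ii).
For $\varphi\in C_c(\R)$,
$$\pi_y(S_f^*\varphi S_g)=\int\varphi(t+y)K_{f,g}(t)\,dt.$$
When $\varphi$ runs through probability densities whose supports shrink to $0$, this converges to $K_{f,g}(-y)$ uniformly in $y$.
Hence $X_f^*X_g\in B$, and in fact $X_f^*X_g\in I_0$ by Lemma \ref{kernel}.

It follows that $X_gd_n\to X_g$ for an approximate unit $(d_n)$ of $B$, and that $\cspa\,\cX^*\cX$ is an ideal contained in $I_0$.
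For $g=1_{(0,1)}u$ and $0<t<1$, we have $\|C_g(t)g-tu_t\|\leq t\kappa(t)$.
So $C_g(t)\neq0$ for all small $t>0$, that is, $y(X_g^*X_g)=0$.
By Proposition \ref{ideals} (i), $X_g^*X_g$ generates $I_0$.
\end{proof}

\begin{lemma}\label{X2}
We have $\cspa\,\cX D\cX^*=A$.
\end{lemma}

\begin{proof}
For $\xi\in\F$, the section $(X_f^*\xi)(-t)$ takes the value $f(t-r)^*\xi(t)$ at $r\in(0,t)$, and vanishes elsewhere.
From this we get $X_gT_sX_f^*=\int S_{g(r)}S_{f(r-s)}^*dr$, the integral being over $r>\max\{0,s\}$.
So for $\psi\in C_c(\R)$ and $T(\psi)=\int\psi(s)T_sds$,
$$X_gT(\psi)X_f^*=\int_0^\infty\!\!\int_0^\infty\psi(r-r')S_{g(r)}S_{f(r')}^*\,dr\,dr'.$$
This operator lies in $A$, since on bounded sets $\psi(r-r')$ is a uniform limit of sums of products of a function of $r$ and a function of $r'$.
It equals $S_gS_f^*$ when $\psi=1$ on a large interval.
As $X_f,X_g\in\cX$ and $BT(\psi)\subset D$, we get $A\subset\cspa\,\cX D\cX^*$.

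Conversely, $T_s$ commutes with $A$, so $D$ is the closed span of the elements $S_k\varphi T(\psi)S_{k'}^*$ with $k,k'\in\F_c$ and $\varphi,\psi\in C_c(\R)$.
The definition of $X_g$ gives $X_gS_k=X_{g*k}$, and $X_g\varphi=X_{g'}$ with $g'(r)=\varphi(-r)g(r)$.
Hence $X_gDX_f^*\subset A$, which gives the other inclusion.
\end{proof}

\begin{proposition}\label{hereditary}
The system $(A,\gamma)$ is conjugate to the restriction of the dual action of $\hg$ to the hereditary subalgebra $\cspa\,I_0DI_0$ of $D$.
\end{proposition}

\begin{proof}
By Lemma \ref{X1}, $\cX$ is a full Hilbert $I_0$-module, and it is separable.
Its algebra of compact operators is Morita equivalent to $I_0$.
So both algebras are purely infinite and have ideal lattice $[-\infty,0]$.
In particular they have no maximal ideal, and hence no non-zero unital quotient.
They are stable by (F2).
By (F9), there is an isomorphism $\Theta:I_0\to\cX$ of Hilbert $I_0$-modules.

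The formula $\Omega(z\eta)=\Theta(z)\eta$, for $z\in I_0$ and $\eta\in\cH$, defines an isometry $\Omega$ from $\cspa\,I_0\cH$ into $\F$.
Since $M_t$ commutes with $B$, we have $xM_t=U_tx$ for all $x\in\cX$, and therefore $\Omega M_t=U_t\Omega$.
For $z,z'\in I_0$ and $d\in D$,
$$\Omega\,zd{z'}^*\,\Omega^*=\Theta(z)\,d\,\Theta(z')^*.$$
By Lemma \ref{X2}, $\Ad\Omega$ is an isomorphism from $\cspa\,I_0DI_0$ onto $A$.
It carries $\Ad M_t$ to $\gamma_t$.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
Let $E$ and $E'$ be non-trivial product systems, with gauge actions $\gamma$ and $\gamma'$.
There is an isomorphism $\Phi:C^*(E)\to C^*(E')$ such that $\Phi\circ\gamma_t=\gamma'_t\circ\Phi$ for all $t\in\R$.
\end{theorem}

\begin{proof}
We use primes for the objects attached to $E'$.
By Proposition \ref{ideals} (ii), Theorem \ref{embed} and (F7), there is an isomorphism $\Psi:B\to B'$ with $\Psi(I_y)=I_y'$ for all $y$.
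The flows $\Psi\hg_s\Psi^{-1}$ and $\hg'_s$ both send $I'_y$ to $I'_{y-s}$, and both have the Rokhlin property by Proposition \ref{rokhlin}.
Approximately inner automorphisms preserve ideals.
So by (F8) we can choose $\Psi$ to satisfy, in addition,
$$\Psi\hg_s\Psi^{-1}=\Ad w_s\circ\hg'_s$$
for a strictly continuous unitary $\hg'$-cocycle $w$ in $M(B')$.

The assignments $z\mapsto\Psi(z)$ and $T_s\mapsto w_sT_s'$ define an isomorphism $D\to D'$ which intertwines the dual actions of $\hg$ and $\hg'$.
Since $\Psi(I_0)=I_0'$, it maps $\cspa\,I_0DI_0$ onto $\cspa\,I_0'D'I_0'$.
Proposition \ref{hereditary} completes the proof.
\end{proof}

\begin{remark}
Non-triviality cannot be omitted.
If $\dim E_t=1$, then $C^*(E)$ is the Wiener--Hopf algebra on $L^2(0,\infty)$, which contains the compact operators as a proper ideal.
Thus, up to conjugacy, product systems give exactly two pairs $(C^*(E),\gamma)$: one for the trivial system and one for all the others.
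\end{remark}

\end{document}
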